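\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Clm}[Th]{Claim}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\f}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\ns}[1]{{}^*\!#1}
\newcommand{\str}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cx}{cx}

\begin{document}

\title{The elementary theory of a mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first-order theory of the mapping class group of any
orientable surface of finite type is decidable. The same holds for braid
groups and for all hyperbolic groups, with or without torsion. For a free
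group $F$ of finite rank, the theories of $\Aut F$ and $\Out F$ are
decidable exactly when the rank is at most two. The key step is that, in a
nonstandard model, the subgroups whose orbits in an asymptotic cone are
subtrees and which contain the stabilizer of the base point are elementary.
\end{abstract}

\maketitle

\section*{Introduction}

In 1997 V.~Tolstykh \cite{To1} showed that conjugations by powers of
primitive elements are first-order definable in the automorphism group of a
non-abelian free group $F$, and deduced that $\Aut F$ is complete. For $F$ of
infinite rank he then interpreted in $\Aut F$ the second-order theory of a
basis \cite{To2}, so the elementary theory of $\Aut F$ is undecidable. That
argument needs infinite rank. It leaves Tarski's decision problem open for
the finitely generated groups $\Aut F$ and $\Out F$, and for their
counterparts for surface groups, the mapping class groups.

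For free groups themselves, G.~Makanin \cite{Ma} decided the existential
theory. O.~Kharlampovich and A.~Myasnikov gave a decision procedure for the
whole theory \cite{KM1} and extended it to torsion-free hyperbolic groups
\cite{KM2}, and Z.~Sela \cite{Se} described the definable sets in these
groups. With torsion allowed, F.~Dahmani and V.~Guirardel \cite{DG} decided
the existential theory, and H.~Liang \cite{Li} treated equations in central
extensions of hyperbolic groups. For mapping class groups there are
structural results on sentences with few quantifiers \cite{AF} and on the
theory of the curve graph \cite{DKN}. To our knowledge, decidability of the
full theory was open for hyperbolic groups with torsion. For general mapping
class groups and braid groups even the solvability of systems of equations
was not known to be decidable.

The aim of this paper is to solve the decision problem for all these groups.
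We prove that \emph{every mapping class group and every braid group has a
decidable first-order theory} (Theorem~\ref{Main}), and that \emph{so does
every hyperbolic group} (Theorem~\ref{Hyp}). For a free group $F$ of finite
rank, \emph{the theories of $\Aut F$ and $\Out F$ are decidable if and only
if the rank is at most two} (Theorem~\ref{AutF}). We use neither Makanin's
algorithm nor quantifier elimination, so for free groups the proof is
independent of \cite{KM1}. It gives no bound on the running time.

The positive results come from one principle (Theorem~\ref{Reduction}). If a
group acts acylindrically on a hyperbolic Cayley graph, and a condition on
its finite subgroups holds, then its theory is decidable provided that the
theory of a large ball is. The generating set may be infinite. For a mapping
class group the ball is made up of stabilizers of curves, which allows an
induction on the surface.

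To prove the principle we build the group inside an arbitrary model of a
recursive set of axioms of arithmetic. At each infinite scale we obtain a
group $\G$ acting transitively on an $\RR$-tree. We call a subgroup of $\G$
\emph{convex} if it contains the stabilizer of the base point and the orbit
of this point is a subtree. The main technical result is that convex
subgroups are elementary (Theorem~\ref{Elementary}). Suppose this is known
for a formula $\psi$. Then isomorphisms between convex subgroups preserve
$\psi$. An element outside a convex subgroup $L$ can be shortened by such an
isomorphism, keeping given parameters from $L$ fixed
(Theorem~\ref{Shortening}). Hence a shortest solution of $\psi$ lies in $L$,
which is the inductive step.

Limit trees and the use of shortest solutions go back to M.~Bestvina,
F.~Paulin, and E.~Rips and Z.~Sela \cite{RS}. Section~\ref{Systems} is a
version of the Rips theory of systems of isometries \cite{GLP}. In particular,
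Proposition~\ref{Independent} is a variant of D.~Gaboriau's theorem on
independent generators \cite{Ga}, and the count in its proof resembles
J.~Cassaigne's count of special factors \cite{Ca}. Free groups over
nonstandard arithmetic are studied in \cite{MN}. The new ingredients are the
induction just described and the surgery of Section~\ref{Short}, which
shortens an element by an infinitesimal proportion of its length.

\section{Notation and preliminaries}

The theory of a finitely generated group is always taken with constants for a
finite generating set. For saturated models and the Keisler--Shelah theorem
see \cite{CK}.

Let $G$ be a countable group with a symmetric, possibly infinite, generating
set $S$. We write $|g|$ for the word length and $d$ for the word metric. Let
$Z$ be a normal subgroup of bounded diameter which is free abelian of finite
rank. Let $\chi$ be a homomorphism from $G$ to a finite group whose kernel
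centralizes $Z$. (For hyperbolic groups $Z$ and $\chi$ will be trivial.) A
subgroup is \emph{small} if it contains $Z$ with finite index. We call these
data \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item[(A1)] The Cayley graph of $G/Z$ with respect to $S$ is hyperbolic, and
$G/Z$ acts on it acylindrically: for every $r$ there are $R,N$ such that at
most $N$ elements move each of two points at distance $\ge R$ by at most $r$.
\item[(A2)] For every $r$ there is $r'$ such that, if a small subgroup $K$ and
its conjugate $g^{-1}Kg$ both lie in the ball of radius $r$, then $g=wh$,
where $w$ centralizes $K$, $\chi(w)=1$ and $|h|\le r'$.
\end{itemize}
Up to Theorem~\ref{Reduction} we work with fixed admissible data. Denote by
$\tau(g)$ the stable translation length; $g$ is \emph{loxodromic} if
$\tau(g)>0$.

\begin{Prop}\label{Facts}
There is an integer $C$ such that the following hold for all $r\ge1$ and
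$x,y\in G$.

{\rm(a)} If $d(x,y)\ge Cr$, the non-loxodromic elements moving both $x$ and
$y$ by at most $r$ lie in at most $C$ cosets of $Z$.

{\rm(b)} Each loxodromic element lies in a unique maximal subgroup $E\ge Z$
with $E/Z$ virtually cyclic, and $E$ is its own normalizer. There is an axis
$A_E\subseteq G$, depending equivariantly on $E$, which is isometric to $\RR$
up to an additive error $C$. A loxodromic $g\in E$ acts on $A_E$ as a
translation by $\tau(g)$ up to the error $C$, and $d(x,A_E)\le C\,d(x,gx)$.

{\rm(c)} If $g\in E$ and $g'\in E'$ are loxodromic and $E\ne E'$, the
$r$-neighbourhoods of $A_E$ and $A_{E'}$ meet in a set of diameter at most
$C(r+\tau(g)+\tau(g'))$.

{\rm(d)} $E$ has a normal infinite cyclic subgroup $\str{t_E}$ with
$[E:Z\str{t_E}]\le C$.

{\rm(e)} If a small subgroup moves $x$ by at most $r$, then it moves by at
most $C$ some point within $Cr$ of $x$.
\end{Prop}

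\begin{proof}
Apart from (d) these are standard consequences of (A1); see
\cite[Lemma~2.2]{Bo}, \cite[Lemma~6.5]{DGO} and \cite{Co}. In (a), the
elements in question move the middle of a geodesic $[x,y]$ by a universally
bounded amount. In (c), a longer overlap makes many commutators $[g^i,g']$
move a long segment boundedly, so two of them agree modulo $Z$. In (e) one
takes a centre of the orbit of $x$.

By \cite[Lemma~6.8]{Os2}, $E/Z$ has a cyclic subgroup of bounded index. So $E$
has a normal abelian subgroup $A\cong Z\times\ZZ$ of bounded index $m$. Summing
the conjugates of a projection $A\to Z$ over $E/A$ gives an $E$-equivariant
homomorphism $A\to Z$ which is multiplication by $m$ on $Z$. Its kernel
satisfies (d).
\end{proof}

Let $\fB$ be a countable many-sorted structure in a finite language, and let
$f$ map one of its sorts $B$ onto $S$. Denote by $\fA$ the structure
consisting of $\fB$, the group $G$, the map $f$, and predicates for the fibres
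of $\chi$.

We regard second-order arithmetic as a recursively axiomatized first-order
theory with two sorts. Code $\fA$ and $Z$ by sets of natural numbers and add
constants for these sets. Let $\Sigma_0$ be obtained by adding finitely many
true sentences, which say that:
\begin{itemize}
\item $G$ is a group generated by the symmetric set $f(B)$, and $Z$ and $\chi$
are as described above;
\item the four-point hyperbolicity inequality holds for $d$;
\item Proposition~\ref{Facts} and the case $r=C$ of (A2) hold.
\end{itemize}
Every numerical constant here (the rank and diameter of $Z$, the hyperbolicity
constant, $C$ and $r'$) is written as a numeral. The theory $\Sigma_0$ is
recursive.

In a model of $\Sigma_0$ the constants define objects $\ns G$, $\ns\fB$,
$\ns\fA$; we keep the letters $Z,\chi,f$. The model need not be elementarily
equivalent to the standard one, and we shall use only the axioms $\Sigma_0$.

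\section{Convex subgroups}

Fix a $(2^{\aleph_0})^+$-saturated model of $\Sigma_0$ and an infinite positive
integer $\lambda$ in it, the \emph{scale}. Let $\G$ be the group of all
$g\in\ns G$ for which $|g|/\lambda$ is finite, and let $\|g\|$ be the standard
part of this ratio. Put $\G_0=\{g:\|g\|=0\}$. The space $T=\G/\G_0$ with the
metric $\|g^{-1}h\|$ is geodesic and $0$-hyperbolic, so it is an $\RR$-tree.
The group $\G$ acts on $T$ transitively, $\G_0$ is the stabilizer of the base
point $o$, and $Z$ acts trivially.

An \emph{arc} is a non-degenerate compact segment, and its \emph{stabilizer}
is the pointwise one. The arc $[x,y]$ is oriented from $x$ to $y$. A
\emph{germ} at $x$ is a class of arcs $[x,y]$ sharing an initial subarc. Arcs
or germs are \emph{equivalent} if they lie in one $\G$-orbit.

If $A_E$ meets $\G$ and $\tau(t_E)/\lambda$ is infinitesimal, the image of
$A_E\cap\G$ in $T$ is a line, which we call \emph{periodic}. An arc or a germ
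is \emph{periodic} if it lies on such a line.

\begin{Lem}\label{Tree}
{\rm(i)} Distinct periodic lines share at most one point. The group of
elements of $\G$ preserving a periodic line has a normal subgroup $V\cong\RR$
which acts on the line simply transitively by translations.

{\rm(ii)} If an arc is not periodic, then for some $\eta>0$ the elements of
$\G$ moving both its ends by less than $\eta$ lie in at most $C$ cosets of $Z$.

{\rm(iii)} If $K$ is the stabilizer of a non-periodic arc containing $p$ and
$q$, then $hq=p$ for some $h\in\G\cap\ker\chi$ centralizing $K$.

{\rm(iv)} Let $J$ be an arc without periodic subarcs. For every arc $I$ and
$r>0$, the elements $g$ for which $gJ\cap I$ has length $\ge r$ lie in finitely
many cosets of $Z$. Moreover, $J$ contains a \emph{stable} arc, that is, one
all of whose subarcs have the same stabilizer.
\end{Lem}

\begin{proof}
The letters refer to Proposition~\ref{Facts}.

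(i) By (c), periodic lines sharing an arc come from the same $E$. So an element
preserving the line normalizes $E$ and hence lies in $E$. The powers
$t_E^m\in\G$ with $m$ divisible by all standard positive integers form a
rational vector space. There is an infinite $n$ with $n!\,\tau(t_E)/\lambda$
infinitesimal, and the multiples of $n!$ show that this space induces every
translation of the line. Let $V$ be a complement to the kernel of its action.
It is normal, since conjugation by an element of $E$ fixes or inverts $t_E$.

(ii) For small $\eta$, (a) bounds the non-loxodromic elements, while (b) and
(c) put all the loxodromic ones in a single $E$. If loxodromic ones exist for
every $\eta$, then by (b) and (d) the arc lies on the periodic line of $E$.

(iii) The group $K$ is small by (ii). By (e) there are $u,v\in\G$ with $uo=q$
and $vo=p$ such that $u^{-1}Ku$ and $v^{-1}Kv$ lie in the ball of radius $C$.
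Apply (A2) to $u^{-1}Ku$ and $g=u^{-1}v$. The element $uwu^{-1}$ is as required.

(iv) Otherwise infinitely many cosets map one subarc of $J$ into $I$. Since $I$
is compact, this contradicts (ii). A subarc whose stabilizer contains the
greatest number of cosets of $Z$ is stable.
\end{proof}

A subgroup $M$ with $\G_0\le M\le\G$ is \emph{convex} if $Mo$ is a subtree. An
arc or a germ \emph{belongs} to $M$ if it is equivalent to one in $Mo$. Thus
$[uo,vo]$ belongs to $M$ if and only if $u^{-1}v\in M$. An isomorphism between
convex subgroups is \emph{strict} if it is the identity on $\G_0$ and preserves
$\chi$.

A \emph{base} $D$ is a formal disjoint union of arcs or lines of $T$. Let $M_D$
consist of $\G_0$ and all $g$ for which $[o,go]$ is covered by finitely many
translates of subarcs of $D$. Since $[o,gho]\subseteq[o,go]\cup g[o,ho]$, this
is a convex subgroup. Its germs are those equivalent to germs of $D$. Choose
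\emph{frames} $u(x)\in\G$ with $u(x)o=x$ for $x\in D$. For $x,y$ in one
component of $D$ put $e(x,y)=u(x)^{-1}u(y)$.

\begin{Lem}\label{Pres}
The group $M_D$ is obtained from $\G_0$ by adjoining the generators $e(x,y)$,
subject to the relations
\begin{equation}\label{R1}
e(x,y)\,e(y,z)=e(x,z)
\end{equation}
and to those of the equalities
\begin{equation}\label{R2}
e(\bar x,\bar y)=c\,e(x,y)\,c',\qquad x\ne y,\quad c,c'\in\G_0,
\end{equation}
which hold in $\G$.
\end{Lem}

\begin{proof}
Let $\widetilde M$ be the group so presented. If $[uo,vo]$ is a point or a
translate of a subarc of $D$, then $u^{-1}v$ lies in $\G_0$ or has the form
$c\,e(x,y)\,c'$. By \eqref{R2} this defines a unique element
$\theta(u,v)\in\widetilde M$. For any $u,v$ with $u^{-1}v\in M_D$, choose a chain
$u=u_0,\dots,u_n=v$ of such pairs, with the points $u_io$ in order along
$[uo,vo]$, and put $\theta(u,v)=\prod\theta(u_{i-1},u_i)$.

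By \eqref{R1}, inserting a further element in the chain does not change the
product. So $\theta(u,v)$ is well defined, it is invariant under left
translations, and $\theta(v,u)=\theta(u,v)^{-1}$. Using chains through the
centre of a tripod we get $\theta(u,v)\theta(v,w)=\theta(u,w)$. Hence
$g\mapsto\theta(1,g)$ is a homomorphism inverse to $\widetilde M\to M_D$.
\end{proof}

The true relations \eqref{R2} correspond to the elements
$g=u(\bar x)\,c\,u(x)^{-1}$ mapping $[x,y]$ onto $[\bar x,\bar y]$. In
particular, two convex subgroups $M_0,M_1$ with no common germ generate a
convex subgroup isomorphic to $M_0*_{\G_0}M_1$.

\section{Systems of isometries}\label{Systems}

Let $D$ be a base consisting of finitely many arcs. A \emph{system} on $D$ is a
finite set $X$ of isometries between subarcs of $D$, each induced by an element
of $\G$. We require $X$ to be closed under inverses and to contain no identity
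map.

A system defines graphs on the points of $D$, on the germs of $D$, and on the
oriented subarcs of length $t$, called \emph{$t$-arcs}. In each case an object
$J$ in $\dom\f$ is joined to $\f J$ by an edge $(\f,J)$, which is identified
with $(\f^{-1},\f J)$. The components of these graphs are the \emph{orbits}. We
call $X$ \emph{independent} if the graph of germs is a forest, and
\emph{complete} if equivalent germs of $D$ lie in one orbit.

Suppose $D$ has no periodic subarc. By Lemma~\ref{Tree}(iv), the orbit $O(J)$
of a $t$-arc $J$ has bounded size for $t\ge t_0>0$. So finitely many words in
$X$ describe all these orbits. Measure sets of $t$-arcs by their initial
points, and put
$$
v_X(t)=\int\frac{dJ}{|O(J)|},\qquad
\beta_X(t)=\int\frac{b_1(O(J))}{|O(J)|}\,dJ ,
$$
where $b_1$ is the first Betti number. Thus $v_X(t)$ is the measure of the
space of orbits. If $t$ is at most the length of every component $I$ and of
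every domain, Euler's formula for the orbits gives
\begin{equation}\label{Euler}
v_X(t)=2\sum_I(|I|-t)-\sum_{\f\in X}(|\dom\f|-t)+\beta_X(t).
\end{equation}
The system is independent if and only if $\beta_X(t)=0$ for all small $t$. In
that case, letting $t\to0$, we obtain
\begin{equation}\label{Cost}
\sum_{\f\in X}|\dom\f|\le2\sum_I|I|.
\end{equation}

\begin{Prop}\label{Independent}
Suppose $D$ has no periodic subarc and carries a system in which every germ has
an infinite orbit. Then there is a base $D'$, consisting of finitely many
subarcs of $D$, such that $M_{D'}=M_D$ and $D'$ carries a complete independent
system.
\end{Prop}

\begin{proof}
We begin with the following fact.

\begin{Clm}
If all germs have infinite $X$-orbits, then $v_X(t)=\kappa t$ for small $t$,
where $\kappa$ is a non-negative integer.
\end{Clm}

\begin{proof}
By dominated convergence, $v_X(t)\to0$ as $t\to0$.

Order the $t$-arcs first by their oriented component and then by their initial
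point. Then $v_X(t)$ is the measure of the set of $t$-arcs which are least in
their orbits. A word in $X$ acts as a translation between oriented components.
So it lowers either all $t$-arcs in its oriented domain $[p,q]$ or none, and the
initial points of these arcs fill $[p,q-t]$. Hence, for $t\ge t_0$, the
non-least arcs form a finite union of such intervals. It follows that $v_X$ is
continuous and piecewise linear with integer slopes.

Let $t+2h$ be less than the lengths of all components and domains. In an orbit
$O$ of $t$-arcs, let $O^+$ and $O^-$ consist of the vertices and edges that
survive when the arcs are prolonged by $h$ forwards and backwards,
respectively. Then $O=O^+\cup O^-$, so the numbers of components satisfy
$$
n(O^+)+n(O^-)\le n(O)+n(O^+\cap O^-).
$$
Integration over the orbits gives $2v_X(t+h)\le v_X(t)+v_X(t+2h)$. Thus $v_X$
is convex near $0$. Its slopes are non-negative integers which do not increase
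as $t$ decreases, so they are eventually constant.
\end{proof}

Among the systems on $D$ containing the given one, choose $X$ with the least
$\kappa$. Let $\f$ be any non-identity isometry between subarcs of $D$ induced
by $\G$. Adding $\f^{\pm1}$ to $X$ cannot increase $v_X$, so it leaves $v_X(t)$
unchanged for small $t$. For such $t$, almost every $t$-arc $J$ in $\dom\f$ is
in the $X$-orbit of $\f J$. The set of these $J$ is closed, because finitely
many words suffice, so it contains every $t$-arc of $\dom\f$. Hence $X$ is
complete.

Fix $r$, less than the lengths of all components and domains, such that $v_X$
is linear on $(0,r]$. Call an unoriented subarc of length $r$ \emph{special} if
some word reverses it, or takes it to an initial or terminal subarc of a
component or of a domain. There are finitely many special arcs. The other
subarcs of length $r$ form finitely many open one-parameter families, the
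\emph{strips}. A member of $X$ defined on one arc of a strip maps the whole
strip onto a strip. A word taking a strip to itself is the identity on it, since
otherwise it would reverse the middle arc.

Choose one strip and one special arc from each orbit. Let $D'$ be the disjoint
union of the chosen special arcs and of the closed arcs swept out by the chosen
strips. Let $X'$ consist of the following maps and their inverses:
\begin{itemize}
\item for each of the two ends of each chosen strip, one map given by a word in
$X$, from the special arc at that end onto its chosen representative;
\item the reflection of each chosen special arc which is reversed by a word.
\end{itemize}
Two $r$-arcs of $D'$ lie in one $X'$-orbit if and only if they lie in one
$X$-orbit. Each $X'$-orbit of $r$-arcs is a star, or two stars joined by an
edge, and so is a tree.

For $t<r$, the map $D'\to D$ also induces a bijection on the orbits of $t$-arcs.
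To construct its inverse, enlarge a $t$-arc $J$ of $D$ to an $r$-arc $\hat J$,
move $\hat J$ into $D'$ by a word, and take the $X'$-orbit of the image of $J$.
By the previous paragraph the result does not depend on the word. It does not
depend on $\hat J$, because one word serves for the closure of a whole strip. It
is constant on $X$-orbits, because a $t$-arc in $\dom\f$ can be enlarged inside
$\dom\f$.

Consequently $M_{D'}=M_D$, the system $X'$ is complete, and $v_{X'}=v_X$ on
$(0,r)$. By \eqref{Euler}, $\beta_{X'}$ is an affine function on $(0,r)$. A word
read along a cycle of $t$-arcs is the identity on its domain, and this domain
has length less than $r$, as there are no cycles of $r$-arcs. For $t\ge r/2$
only finitely many words can be read along simple cycles. So $\beta_{X'}$
vanishes near $r$, and therefore on all of $(0,r)$.
\end{proof}

Call a convex subgroup $M$ an \emph{atom} if it has these two properties:
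\begin{itemize}
\item $M$ is contained in every convex subgroup with which it shares a germ;
\item for all $b_1,\dots,b_k\in M$ and $\eta>0$ there is a strict automorphism
$\theta$ of $M$ with $\|\theta b_i\|<\eta$ for all $i$.
\end{itemize}

\begin{Prop}\label{Atoms}
A germ which is periodic, or has an infinite orbit under some system, belongs
to an atom.
\end{Prop}

\begin{proof}
Suppose first that the germ lies on a periodic line $D$. We may assume that
$o\in D$. Since $V$ is transitive on $D$, the group $M_D$ has the first
property. Choose the frames in $V=\{u(t):t\in\RR\}$. By Lemma~\ref{Tree}(i), the
relations \eqref{R2} have the form $u(\pm t)=c\,u(t)\,c^{-1}$, where $c\in\G_0$
preserves $D$ and the sign depends only on $c$. Also $V\le\ker\chi$, since $V$
is divisible. So $u(t)\mapsto u(t/n)$ defines a strict automorphism for each
$n\ge1$, which gives the second property.

Now let $\xi$ be a non-periodic germ with an infinite orbit.

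\emph{I. A minimal system.} Restrict the members of the system to the interiors
of their domains. Imanishi's theorem \cite[Theorem~3.1]{GLP} says that, after
finitely many points are removed, the base splits into finitely many invariant
open sets. Each is a finite union of intervals, and in each the orbits are
either of bounded size or all dense. The germ $\xi$ points into a set $U$ of the
second kind.

Let $D$ be the disjoint union of the closures of the intervals of $U$, with the
restricted system. Every germ of $D$ has a dense orbit. This is clear for germs
at points of $U$. The orbit of a germ at an end of $D$ contains a germ at a
point of $U$, for otherwise it would be finite and nearby points would have
finite orbits.

By compactness, each component of $D$ is therefore a finite union of translates
of subarcs of any prescribed subarc of $D$. Hence $D$ has no periodic subarc,
and $M=M_D$ has the first property of an atom. Cutting and translating the
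components, we may assume that they all lie in one stable arc containing $o$.
Let $K$ be its stabilizer and $N$ the normalizer of $K$ in $\G_0$. By
Proposition~\ref{Independent}, we may also assume that $D$ carries a complete
independent system $X$.

\emph{II. A quadratic presentation.} By Lemma~\ref{Tree}(iii), choose frames
which centralize $K$ and lie in $\ker\chi$. If $g_\f\in\G$ induces $\f\in X$,
then $c(\f,x)=u(\f x)^{-1}g_\f u(x)$ lies in $N$. In the presentations below
every generator normalizes $K$, and we always include the relations describing
its action on $K$. By completeness and compactness, each relation \eqref{R2}
follows from these, from \eqref{R1}, and from
\begin{equation}\label{Band}
e(\f x,\f y)=c(\f,x)\,e(x,y)\,c(\f,y)^{-1},\qquad x,y\in\dom\f,\quad \f\in X.
\end{equation}

Cutting $\f$ and $\f^{-1}$ in two does not change the graph of germs. Cut each
reflection $\f=\f^{-1}$ at its centre. Then $X$ consists of pairs
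$\f\ne\f^{-1}$, the \emph{bands}. Call an edge $(\f,x)$ of the graph of points
\emph{inner} if $x$ is interior to $\dom\f$. The inner edges form a forest,
because a cycle of them, traversed twice, would lift to a reduced closed path of
germs.

Let $\Omega$ be the finite set consisting of the ends of all components and
domains, and of the vertices of the reduced paths of inner edges joining two
such ends. Cut the bands along the edges of these paths. Now
\begin{equation}\label{Forest}
\text{each tree of inner edges contains at most one point of }\Omega .
\end{equation}
The set $\Omega$ cuts $D$ into \emph{pieces}. Let $Q$ be obtained from $\G_0$ by
adjoining one generator for each piece and, for each band, the relation
\eqref{Band} with $[x,y]=\dom\f$.

To get $M$ from $Q$, one adjoins a generator $z_x=e(x^-,x)$ for each
$x\notin\Omega$, where $x^-$ is the preceding point of $\Omega$, and one relation
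for each inner edge. That relation eliminates $z_x$ at either end $x\notin\Omega$
of the edge. So by \eqref{Forest}
$$
M=Q*_K(K\times F),
$$
where $F$ is free on elements $z_x$, one from each tree missing $\Omega$. The
trees are countable, so we can choose these $x$ in such a way that the basis of
$F$ contains a sequence with norms tending to $0$.

If a generator of $Q$ occurs exactly once in the band relations, eliminate it
together with its relation. If it does not occur, add it to the basis of $F$.
Repeat this until every remaining generator occurs at least twice. The remaining
bands form an independent system on the union of the remaining pieces. By
\eqref{Cost}, each remaining generator occurs \emph{exactly} twice. We keep the
letters $Q$ and $F$, and from now on consider only this subsystem.

Permutations of the basis of $F$ make any finitely many of its members
arbitrarily short. It remains to find automorphisms of $Q$ which fix $\G_0$,
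preserve $\chi$, and make the generators of $Q$ arbitrarily short.

\emph{III. The surface.} Regard each band relation as a polygon, with sides
labelled by generators and corners labelled by elements of $N$. Gluing equally
labelled sides gives a closed, possibly disconnected, surface. The following
moves change neither $Q$, nor the surface, nor its set of vertices:
\begin{itemize}
\item[$(\alpha)$] draw a diagonal in a face, or erase an edge between two
distinct faces;
\item[$(\beta)$] multiply a generator on one side by an element of $N$, and
correct the two adjacent corner labels.
\end{itemize}
The product of the labels around a vertex changes only by conjugation in $N$.

Suppose $x\in\Omega$ is interior to $\dom\f$. By \eqref{Forest}, $\f x$ is
interior to a piece $e$. Cut the band along $(\f,x)$ and add $\f x$ to $\Omega$.
This amounts to drawing two diagonals from the corner $x$ to the ends of the
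side $e$, adjusting them by $(\beta)$, and erasing $e$. Property \eqref{Forest}
persists, and $\f x$ is interior to the other domain containing $e$, so the cut
can be continued. Continue it for $n$ steps, starting from each of the original
pairs $(\f,x)$.

Move one of the new pieces $J$ by a reduced word in the original bands. As long
as the interior of its image misses the original set $\Omega$, the word can be
prolonged. If the interior met that set within $n$ steps, one of our cuts would
have divided $J$. By independence the successive images are distinct, so the
orbit of $J$ has more than $n$ elements. By Lemma~\ref{Tree}(iv), the lengths of
the new pieces tend to $0$ as $n\to\infty$.

For each $n$, erase edges until each component of the surface has one face. The
number of edges left does not depend on $n$. By $(\beta)$, which preserves
norms, make all corner labels trivial except one at each vertex, and make that
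one equal to a fixed element or its inverse. There are now finitely many
possibilities for the face relations and for the values of $\chi$ on the
generators. If $Z=1$, the same is true of the actions of the generators on $K$.

For general $Z$ one more normalization is needed. Let $m=[K:Z]$, and let $Z'$ be
the kernel of the norm map $z\mapsto\prod_{k\in K/Z}kzk^{-1}$ on $Z$. It is
normalized by the normalizer of $K$. It acts faithfully on $K$ by conjugation,
since $Z$ is torsion-free. Its image has finite index in the image of $N$ in
$\Aut K$. Indeed, the automorphisms trivial on $Z$ and on $K/Z$ have finite
index there; they are cocycles $K/Z\to Z$, and $m^2$ times any cocycle is
induced by $Z'$. Multiply the generators by elements of $Z'$ so that their
actions lie in a fixed finite set. Each face relator acquires a factor from
$Z'$, and this factor is determined by the fact that the relator acts trivially
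on $K$.

Thus one presentation, with the same values of $\chi$, occurs for infinitely
many $n$. Sending the generators of its first occurrence to those of the later
ones gives the required automorphisms of $Q$.
\end{proof}

\section{Shortening}\label{Short}

We now treat the germs not covered by Proposition~\ref{Atoms}. The conclusion
below concerns the nonstandard integer $|b|$; the real number $\|b\|$ will not
change.

\begin{Prop}\label{Surgery}
Let $a_1,\dots,a_k,b\in\G\setminus\G_0$, and let $D$ be the base consisting of
the arcs $[o,a_io]$ and $[o,bo]$. Suppose $[o,bo]$ has a germ $\xi$ which is not
periodic, is not equivalent to a germ of any $[o,a_io]$, and has a finite orbit
under every system on $D$. Then there is a strict isomorphism $\theta$ of $M_D$
onto a convex subgroup such that $\theta a_i=a_i$ and $|\theta b|<|b|$.
\end{Prop}

\begin{proof}
Choose frames equal to $1$ at the initial points, and to $a_i$ and $b$ at the
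terminal points. For each non-periodic subarc $[x,y]$ of $D$ and each subarc
$[\bar x,\bar y]$, choose a rational $\eps>0$ with two properties. First,
$10\eps$ is less than the length of $[x,y]$. Second, every $g\in\G$ taking $x,y$
to within $10\eps$ of $\bar x,\bar y$ takes them exactly to $\bar x,\bar y$. This
is possible by Lemma~\ref{Tree}(ii).

We look for elements $u'(x)\in\ns G$, $x\in D$, satisfying the following
conditions, in which $e'(x,y)=u'(x)^{-1}u'(y)$.
\begin{enumerate}
\item $\chi(u'(x))=\chi(u(x))$ for all $x$; $u'(x)=u(x)$ on the arcs $[o,a_io]$
and at the initial point of $[o,bo]$; and $|u'(bo)|<|b|$.
\item $\bigl||e'(x,y)|-|e(x,y)|\bigr|\le\lambda/n$ for all standard $n\ge1$.
\item $e'(x,y)=e(x,y)$ if $[x,y]$ is periodic.
\item For $[x,y]$, $[\bar x,\bar y]$ and $\eps$ as above, and all $c,c'$ of length
at most $\eps\lambda$,
$$
e'(\bar x,\bar y)=c\,e'(x,y)\,c'\iff e(\bar x,\bar y)=c\,e(x,y)\,c'.
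$$
\end{enumerate}
These conditions suffice. By (2) the points $u'(x)o$ form a base $D'$ isometric
to $D$, with frames $u'(x)$. By (3) and (4) the relations \eqref{R2} are the same
for $D$ and $D'$. By Lemma~\ref{Pres} and (1), $e(x,y)\mapsto e'(x,y)$ is then the
required isomorphism.

There are $2^{\aleph_0}$ conditions, each first-order with parameters. By
saturation it is enough to satisfy finitely many. They mention finitely many
points of $D$. Let $\eps_0>0$ be a lower bound for the numbers $\eps$ and $1/n$
occurring in them. Let $X$ be the system formed by those non-identity isometries
$[x,y]\to[\bar x,\bar y]$ from the conditions (4) which are induced by $\G$, and by
their inverses.

Let $g_1\xi,\dots,g_m\xi$ be the $X$-orbit of $\xi$, and let $K$ be the stabilizer
of $\xi$. Choose an initial arc $J$ of $\xi$ so short that:
\begin{itemize}
\item the stabilizer of $J$ is $K$ (possible by Lemma~\ref{Tree}(ii));
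\item the arcs $g_jJ$ lie in $D$, and their interiors are disjoint and contain
none of the mentioned points;
\item $m|J|<\eps_0/2$.
\end{itemize}
The arcs $g_jJ$ all lie in $[o,bo]$, and none of them lies in a periodic arc.

\emph{I. Markers.} We choose an arc $U=[p,q]$ in the interior of $J$ and an
element $h\in\G\cap\ker\chi$ which centralizes $K$ and satisfies $hq\in[p,q)$.

(a) Suppose $J$ can be taken without periodic subarcs. Choose a stable arc $J^*$
inside $J$, with stabilizer $K^*\ge K$. By Lemma~\ref{Tree}(iv), only countably
many cosets of $Z$ map a subarc of $J^*$ into $D$. So we can choose distinct $p,q$
in the interior of $J^*$ with the following property: no germ of $J^*$ at $p$ and
germ of $J^*$ at $q$ are equivalent to germs of $D$ at one and the same point. By
Lemma~\ref{Tree}(iii), take $h\in\ker\chi$ centralizing $K^*$ with $hq=p$.

(b) Otherwise periodic subarcs accumulate at the origin of $\xi$. Since $\xi$ is
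not periodic, some maximal periodic subarc $U$ of $D$ lies in the interior of
$J$. The base $D$ has countably many maximal periodic subarcs. Take $h$ in the
group $V$ of the line through $U$, so that $hq$ is interior to $U$ and $[p,hq]$
differs in length from all of them. The group $K$ fixes this line and normalizes
$V$, so it centralizes $h$.

Call the arcs $U_j=g_jU$ \emph{markers}. When travelling along $D$, put
$\rho_j=g_jhg_j^{-1}$ if $U_j$ is crossed from $g_jp$ to $g_jq$, and let $\rho_j$ be
the inverse of this element otherwise. For $x$ outside the markers, let $R_x$ be
the product of the $\rho_j$ met between the initial point of its component and
$x$, in that order. Then $R_x^{-1}R_y$ is the corresponding product along
$[x,y]$. Put
$$
u'(x)=R_xu(x),\qquad x'=R_xx .
$$
The points $x'$ lie on a path obtained from $D$ by collapsing each marker to a
point in case (a), and by shortening it in case (b). This path does not
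backtrack: in case (a) by the choice of $p,q$, and in case (b) by the maximality
of $U$. So it forms a base $D'$. Conditions (1), (2), (3) from our finite list
clearly hold.

\emph{II. No new coincidences.} Let $x,y,\bar x,\bar y$ lie outside the markers.

\begin{Clm}\label{Back}
If $g'\in\G$ maps $[x',y']$ onto $[\bar x',\bar y']$, then
$g=R_{\bar x}^{-1}g'R_x$ maps $[x,y]$ onto $[\bar x,\bar y]$.
\end{Clm}

\begin{proof}
The element $g'$ matches the images of the markers in the two arcs. In case (a),
the two germs of $D'$ at a collapsed marker cannot go to the two germs at any
other kind of point, by the choice of $p,q$. In case (b), the shortened markers
are the only maximal periodic subarcs of $D'$ of their length.

Hence $g$ maps the part of $[x,y]$ before its first marker $U_i$ onto the part of
$[\bar x,\bar y]$ before its first marker $U_j$. In case (a), $g_j^{-1}gg_i$ then
fixes a germ of $J^*$ at $p$ or at $q$, so it lies in $K^*$. In case (b) it
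preserves the line through $U$, and so normalizes $V$. In both cases $gU_i=U_j$
and $g\rho_ig^{-1}=\rho_j$. Therefore the formula for $g$ gives the same element
when $x,\bar x$ are replaced by corresponding points just beyond these markers.
The claim follows by induction on the number of markers.
\end{proof}

\emph{III. Condition {\rm(4)}.} Take a pair of arcs from our finite list, and let
$g\in\G$ map $[x,y]$ onto $[\bar x,\bar y]$. It matches the germs $g_j\xi$ lying in
the two arcs. If $gg_i\xi=g_j\xi$, then $g_j^{-1}gg_i\in K$, so $gU_i=U_j$ and
$g\rho_ig^{-1}=\rho_j$. Hence
\begin{equation}\label{Const}
R_{gz}\,g\,R_z^{-1}\ \text{ is the same for all $z\in[x,y]$ outside the markers.}
\end{equation}

Suppose $e(\bar x,\bar y)=c\,e(x,y)\,c'$ with $|c|,|c'|\le\eps\lambda$. Then
$g=u(\bar x)\,c\,u(x)^{-1}$ takes $x,y$ to within $\eps$ of $\bar x,\bar y$, and so
exactly to them. Comparing $z=x$ with $z=y$ in \eqref{Const} gives
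$e'(\bar x,\bar y)=c\,e'(x,y)\,c'$.

Conversely, suppose this last equality holds. Then $g'=u'(\bar x)\,c\,u'(x)^{-1}$
takes $x',y'$ to within $\eps$ of $\bar x',\bar y'$. So it maps into
$[\bar x',\bar y']$ all points of $[x',y']$ farther than $\eps$ from the ends. The
markers have total length less than $\eps/2$. We can therefore choose two such
points $x_1',y_1'$, within $2\eps$ of $x',y'$ respectively, so that neither they
nor their images $\bar x_1',\bar y_1'$ lie in the image of a marker.

By Claim~\ref{Back}, $g=R_{\bar x_1}^{-1}g'R_{x_1}$ takes $x_1,y_1$ to
$\bar x_1,\bar y_1$. So it takes $x,y$ to within $10\eps$ of $\bar x,\bar y$, and
hence exactly to them. Now \eqref{Const} gives
$g'=R_{\bar x}gR_x^{-1}=R_{\bar y}gR_y^{-1}$. Thus $c=u(\bar x)^{-1}gu(x)$ and
$c'=u(y)^{-1}g^{-1}u(\bar y)$, and $e(\bar x,\bar y)=c\,e(x,y)\,c'$.
\end{proof}

\begin{Th}\label{Shortening}
Let $L$ be convex, $a_1,\dots,a_k\in L$ and $b\in\G\setminus L$. Then there is a
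strict isomorphism $\theta$ between convex subgroups, defined on all these
elements, such that $\theta a_i=a_i$ and $|\theta b|<|b|$.
\end{Th}

\begin{proof}
We may discard the $a_i$ lying in $\G_0$. If Proposition~\ref{Surgery} does not
apply, then by Proposition~\ref{Atoms} each germ of $[o,bo]$ belongs to $L$ or to
an atom. By compactness, $b=b_1\cdots b_n$, where $\|b\|=\sum\|b_j\|$, each
$\|b_j\|$ is positive, and each $b_j$ lies in $L$ or in an atom.

Since $b\notin L$, one of these atoms, say $M_1$, is not contained in $L$. It
shares no germ with $L$ or with a different atom. So it shares none with the
convex subgroup $M_0$ generated by $L$ and the other atoms that occur. On
$M_0*_{\G_0}M_1$, let $\theta$ be the identity on $M_0$, and on $M_1$ a strict
automorphism shortening all the $b_j$ that lie there. Then
$\|\theta b\|<\|b\|$.
\end{proof}

\section{Decidability}

Since $f(\ns B)\subseteq\G_0$, a convex subgroup $L$ together with all of
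$\ns\fB$ forms a substructure $\fA_L$ of $\ns\fA$. A strict isomorphism, extended
by the identity on $\ns\fB$, is an isomorphism of such substructures.

\begin{Th}\label{Elementary}
For every convex subgroup $L$, at every infinite scale, $\fA_L$ is an elementary
substructure of $\ns\fA$.
\end{Th}

\begin{proof}
We show by induction on a formula that its truth values in $\fA_L$ and in
$\ns\fA$ agree, for all scales and all $L$ at once. The only step needing an
argument is that of $\exists y\,\psi(a,y)$, where $y$ ranges over the group and
$a$ is a tuple from $\fA_L$. Suppose this formula holds in $\ns\fA$. By the
induction axioms, $\psi(a,y)$ has a solution $b$ of least length. It suffices to
show that $b\in L$.

Suppose not. If $b\notin\G$, replace the scale by $|b|$ and replace $L$ by the new
group $\G_0$, which contains the old $L$. So we may assume $b\in\G\setminus L$. Let
$\theta\colon M\to M'$ be given by Theorem~\ref{Shortening}. By the inductive
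hypothesis $\psi(a,b)$ holds in $\fA_M$. Hence $\psi(a,\theta b)$ holds in
$\fA_{M'}$ and, by the inductive hypothesis again, in $\ns\fA$. This contradicts
the choice of $b$.
\end{proof}

\begin{Prop}\label{Finite}
In any model of $\Sigma_0$, the group $G_{\rm fin}$ of elements of standard length
forms, together with $\ns\fB$, an elementary substructure of $\ns\fA$.
\end{Prop}

\begin{proof}
Let $b$ be a shortest solution of a formula with parameters in this
substructure. It remains shortest in a saturated elementary extension of the
model. If $|b|$ were infinite, Theorem~\ref{Elementary} for $L=\G_0$ at the scale
$|b|$ would give a shorter solution. So $b\in G_{\rm fin}$, and the Tarski--Vaught
test applies.
\end{proof}

We can now prove the principle stated in the Introduction.

\begin{Th}\label{Reduction}
Let $G,S,Z,\chi$ be admissible, and let $\fB$ have a decidable theory. Suppose
that the fibres of $\chi\circ f$ and all the sets
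$$
W_n=\{(b_1,\dots,b_n)\in B^n: f(b_1)\cdots f(b_n)=1\}
$$
are parameter-free definable in $\fB$. Then the theory of $\fA$ is decidable.
\end{Th}

\begin{proof}
In any model of $\Sigma_0$, the Cayley graph of $G_{\rm fin}$ with respect to
$f(\ns B)$ is an ordinary hyperbolic graph with a fixed constant. So there is an
integer $n_0$, the same for all models, such that $G_{\rm fin}$ is defined by its
relations of length at most $n_0$.

Let $\Sigma$ consist of $\Sigma_0$, the theory of $\fB$, and the finitely many true
sentences saying that the given formulae define $W_1,\dots,W_{n_0}$ and the fibres
of $\chi\circ f$. This set of axioms is recursive, and the standard model
satisfies it.

Take two models of $\Sigma$. Their structures $\ns\fB$ are elementarily
equivalent. By the Keisler--Shelah theorem we may assume, after passing to
ultrapowers, that they are isomorphic. The isomorphism preserves the defining
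relations of $G_{\rm fin}$ and the values of $\chi$ on the generators. So it extends
to the substructures in Proposition~\ref{Finite}, and the two structures $\ns\fA$
are elementarily equivalent.

By the completeness theorem, $\Sigma$ proves or refutes every sentence about $\fA$.
A search through the proofs decides which.
\end{proof}

\begin{Th}\label{Hyp}
Every hyperbolic group has a decidable first-order theory. So does every finitely
generated torsion-free group which is hyperbolic relative to finitely many
subgroups with decidable theories.
\end{Th}

\begin{proof}
Let $Z$ and $\chi$ be trivial. For a hyperbolic group take $S$ finite, and let $\fB$
be the set $S$ with all its elements named. Condition (A1) is clear. In (A2) there
are finitely many possibilities for $K$ and for the map $k\mapsto g^{-1}kg$ on it.
Fix one element $h$ inducing each such map, and put $w=gh^{-1}$.

In the relative case let $S$ be the union of a finite generating set and the
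peripheral subgroups. Let $\fB$ consist of these subgroups, as separate sorts, and
of finitely many named points; its theory is decidable. Here and below we may take
for $B$ any set interpretable in $\fB$, by adding it as a sort. Condition (A1)
holds by \cite{Os1} and \cite[Proposition~5.2]{Os2}, and (A2) is trivial. The
relative Dehn function is finite \cite{Os1}. So a relation of length $n$ is derived
in a bounded number of steps from the multiplication tables of the peripheral
subgroups and finitely many other relations. This defines $W_n$ in $\fB$.
\end{proof}

{\sc Remark.} The second statement covers limit groups and the fundamental groups
of hyperbolic manifolds of finite volume, whose peripheral subgroups are virtually
abelian.

\section{Automorphism groups}

Let $Y$ be a connected compact orientable surface with finitely many interior
punctures and with one marked point on each boundary circle. Let $G(Y)$ be the
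group of isotopy classes of homeomorphisms preserving the set of marked points;
they may reverse the orientation. Let $P(Y)$ be the normal subgroup of finite index
which preserves the orientation and fixes every puncture and marked point. The
usual mapping class groups, pure, full or extended, lie between $P(Y)$ and $G(Y)$.
This includes the braid groups. We refer to \cite{FM} for the basic facts.

Suppose the Euler characteristic is negative. Put $\cx(Y)=3g-3+n$, where $g$ is
the genus and $n$ counts punctures and boundary circles. Let $Z$ be generated by
the boundary twists, and let $\chi$ be the map $G(Y)\to G(Y)/P(Y)$. For
$\cx(Y)\ge1$ the group $G=G(Y)$ acts on the curve graph, which is the Farey graph
when $\cx(Y)=1$. Let $S$ consist of a finite generating set and the stabilizers
$G_c$ of finitely many curves $c$ representing all orbits.

\begin{Lem}\label{Adm}
These data are admissible.
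\end{Lem}

\begin{proof}
The Cayley graph is equivariantly quasi-isometric to the curve graph. This graph
is hyperbolic \cite{MM1} and $G/Z$ acts on it acylindrically \cite{Bo}, which gives
(A1).

For (A2) we use the coarse barycentres of Durham, Minsky and Sisto \cite{DMS}. For
each $k$ there is a symmetric map $(G/Z)^k\to G/Z$ with two properties. It is
equivariant up to an error bounded in the word metric of a finite generating set.
Its value lies in the hierarchical hull of the $k$ points, and so, in the curve
graph, lies boundedly near the geodesics joining them.

Finite subgroups of $G/Z$ have bounded order. Let $K$ and $g$ be as in (A2), and take
the barycentre of the elements of $K/Z$. We obtain $h_1\in G$, with $|h_1|$ bounded
in terms of $r$, such that $K_1=h_1^{-1}Kh_1$ belongs to a fixed finite list of
subgroups. Choose $h_2$ and $K_2$ in the same way for $g^{-1}Kg$. Then
$g'=h_1^{-1}gh_2$ conjugates $K_1$ to $K_2$.

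The group $G$ acts on $Z$ through a finite group, and $H^1(K_1/Z;Z)$ is finite. So
conjugations induce only finitely many isomorphisms $K_1\to K_2$ up to conjugation
by $Z$. Hence some $h_3$ of bounded length induces the same isomorphism as $g'$ and
has the same value of $\chi$. Take $h=h_1h_3h_2^{-1}$ and $w=gh^{-1}$.
\end{proof}

\begin{Lem}\label{Area}
The curve graph is the $1$-skeleton of a $2$-complex, with finitely many $G$-orbits
of cells, in which every loop of length $n$ bounds a disc of area bounded in terms
of $n$.
\end{Lem}

\begin{proof}
If $\cx(Y)\ge3$, the curve complex is simply connected and satisfies a linear
combinatorial isoperimetric inequality, by a theorem of R.~Webb \cite{We}.

In the remaining cases attach $2$-cells along the isometrically embedded cycles. Any
other loop splits into two shorter loops, so the areas are bounded. By hyperbolicity
the attached cycles have bounded length. In the Farey graph they are the triangles.

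For $\cx(Y)=2$ we use subsurface projections \cite{MM2}, as Webb does. The curve
graph has no triangles, and two curves have at most one common neighbour. A proper
subsurface $W$ carrying a projection is an annulus about a curve $c$ or a
complementary component of $c$. The curves with empty projection to $W$ are $c$ and
its neighbours in the first case, and $c$ alone in the second. On an isometrically
embedded cycle such curves form a subpath. So the other vertices are joined by a path
of bounded length all of whose vertices cut $W$, and their projections to $W$ are
boundedly close.

A bound on all subsurface projections gives a bound on intersection numbers
\cite{CR}. Hence these cycles fall into finitely many orbits.
\end{proof}

We are ready for the main result.

\begin{Th}\label{Main}
Every group between $P(Y)$ and $G(Y)$ has a decidable first-order theory. In
particular this holds for the mapping class groups of all orientable surfaces of
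finite type, for all braid groups, and for $\Aut\pi$ and $\Out\pi$, where $\pi$ is the
fundamental group of a closed orientable surface.
\end{Th}

\begin{proof}
If the Euler characteristic is non-negative, $G(Y)$ is virtually free and
Theorem~\ref{Hyp} applies. For the other surfaces we prove more. Let $\fB_k$ have the
sort $(\ZZ,+,1)$ and, for each of the finitely many types of $Y$ with $\cx(Y)\le k$,
the group $G(Y)$ with named generators and a predicate for $P(Y)$. Equip it with
\begin{itemize}
\item the homomorphisms $\ZZ\to P(Y)$ given by the boundary twists;
\item the homomorphisms $P(Y')\to P(Y)$ obtained by identifying $Y'$ with a component
of $Y$ cut along a curve.
\end{itemize}
Up to conjugation in $G(Y')$ and in $G(Y)$ there are finitely many such maps, so
finitely many symbols make all of them definable. We show by induction that the
theory of $\fB_k$ is decidable.

For $k=0$ each $P(Y)$ is generated by the boundary twists, so $\fB_0$ is
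interpretable in $(\ZZ,+,1)$. For $k\ge1$ we add the groups $G=G(Y)$ with $\cx(Y)=k$
one at a time. Let $\fB\supseteq\fB_{k-1}$ be the structure already built.

Each stabilizer $G_c$ is interpretable in $\fB$. Indeed, the product of the groups
$P(Y')$ over the components of $Y$ cut along $c$ maps onto a normal subgroup of finite
index in $G_c$. The kernel is generated by the quotient of the two boundary twists
corresponding to $c$ \cite[Theorem~3.18]{FM}, so it is definable. Each of finitely many
coset representatives acts by homeomorphisms between the components, that is, by
conjugations with fixed elements of the groups $G(Y')$.

For adjacent curves $c,c'$, the identification of the two copies of
$G_c\cap G_{c'}$ is definable. If $k\ge2$, this group contains with finite index the
image of the product of the groups $P(Y'')$, taken over the components of $Y$ cut along
$c\cup c'$. That product maps definably to $G_c$ and to $G_{c'}$. If $k=1$, the group
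contains $Z$ with finite index.

Apply K.~Brown's theorem \cite{Br} to the complex of Lemma~\ref{Area}. It presents $G$
by the elements of the groups $G_c$ and finitely many further letters. The defining
relations are the multiplication tables of the $G_c$, the identifications of finitely
many edge stabilizers, and finitely many others. They have bounded length and form a
definable family.

Let $B$ be this set of generators, with the further letters closed under inverses and
including a generating set of $G$. Let $f\colon B\to G$ be the natural map. A relation of
length $n$ traces a loop of length $O(n)$ in the curve graph. Inserting or removing a
backtrack or the boundary of a cell in this loop costs a bounded number of defining
relations. So by Lemma~\ref{Area} the relation is derived in a number of steps bounded
in terms of $n$. Hence $W_n$ is definable in $\fB$. The fibres of $\chi\circ f$ are
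definable too, since $\chi$ is trivial on the images of the groups $P(Y')$.

By Lemma~\ref{Adm} and Theorem~\ref{Reduction}, $\fB$ together with $G$, $\chi$ and $f$
has a decidable theory. The new homomorphisms into $P(Y)$ are definable from $f$. This
completes the induction.

Every group between $P(Y)$ and $G(Y)$ is a finite union of fibres of $\chi$, and so is
definable. By the Dehn--Nielsen--Baer theorem, $\Out\pi$ and $\Aut\pi$ are, in genus at
least two, the groups $G(Y)$ of the closed and of the once-punctured surface.
\end{proof}

\begin{Th}\label{AutF}
Let $F$ be a free group of finite rank. The theories of $\Aut F$ and $\Out F$ are
decidable if the rank is at most two. Otherwise both groups interpret the ring $\ZZ$,
and their theories are undecidable.
\end{Th}

\begin{proof}
In rank at most one the groups are finite. In rank two, $\Out F=\mathrm{GL}_2(\ZZ)$ is
hyperbolic. The group $\Aut F$ is the subgroup of $G(Y)$ fixing both punctures, where
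$Y$ is the twice-punctured torus. So Theorems~\ref{Hyp} and~\ref{Main} apply.

Let now $F=A*\str t$, where $A$ has a basis containing two distinct elements $a,b$. For
$u\in A$ let $l_u$ and $r_u$ fix $A$ pointwise and send $t$ to $ut$ and $tu$,
respectively. We claim that the group $R=\{r_u\}\cong A$ is definable in $\Out F$ and
in $\Aut F$.

Let $\sigma\in\Aut F$ commute in $\Out F$ with all $l_u$, which is a finite condition.
Comparing cyclically reduced forms, we see that the conjugacy classes fixed by all
$l_u$ are those meeting $A$. So every element of $\sigma A$ is conjugate into $A$, and
hence so is $\sigma A$. Being a free factor of the same rank, it is conjugate to $A$.
After multiplying $\sigma$ by an inner automorphism, we have $\sigma A=A$ and
$\sigma t=t^{\pm1}v$ with $v\in A$.

The automorphisms $\sigma l_u$ and $l_u\sigma$ agree on $A$ and in $\Out F$, so they
are equal. Evaluating them at $t$ gives $\sigma(u)\,t^{\pm1}v=(ut)^{\pm1}v$, whence
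$\sigma=r_v$. Thus $R$ is the centralizer of the $l_u$ in $\Out F$. In $\Aut F$ it is the
centralizer of the $l_u$ and of the conjugations by $a$ and $b$.

The normalizer of $R$ induces on $R$ all its automorphisms. So both groups interpret $A$
together with the action of $\Aut A$. The automorphisms fixing $bab^{-1}$ and all basis
elements other than $b$ are exactly the maps $\f_m\colon b\mapsto ba^m$, $m\in\ZZ$. They
form a definable copy of $(\ZZ,+,1)$, in which
$$
m\mid n\iff\exists x\in A\ \bigl(x\,\f_n(b)=b\,\f_m(x)\ \text{ or }\
x\,\f_{-n}(b)=b\,\f_m(x)\bigr).
$$
Indeed, if $\pm n=jm$ with $j\ge0$, take $x=b\,\f_m(b)\cdots\f_{(j-1)m}(b)$, the empty
product if $j=0$. Conversely, comparing exponent sums of $a$ shows that $\pm n$ is $m$
times the exponent sum of $b$ in $x$.

Addition and divisibility define multiplication (cf.\ \cite{Ro}): $y=n^2+n$ if and only
if $y$ is a least common multiple of $n$ and $n+1$, and $y-2n$ is one of $n$ and $n-1$. So
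the ring $\ZZ$ is interpretable in both groups. Their theories are therefore undecidable,
even without constants.
\end{proof}

\end{document}
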